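# Orlov's conjecture in characteristic zero and the sharpness of Oppermann's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bounded derived category of a smooth separated variety of dimension $n$ over a field of characteristic zero has Rouquier dimension $n$. This is Orlov's conjecture in characteristic zero. The same holds for smooth separated Deligne–Mumford stacks with quasi-projective coarse space. Consequently, Oppermann's lower bound for the dimension of the derived category is attained by endomorphism algebras of tilting bundles, including all tensor products of canonical algebras. We reduce the existence of an optimal generator to the vanishing of one Hochschild class, and prove that vanishing by algebraic K-theory.

## 1. Introduction

For classes $\mathcal S,\mathcal S'$ of objects in a triangulated category $\mathcal D$, let $\mathcal S*\mathcal S'$ consist of the middle terms of triangles $Y'\to Y\to Y''\to Y'[1]$ with $Y'\in\mathcal S$ and $Y''\in\mathcal S'$. Let $\langle G\rangle_r$ consist of the direct summands of objects of $\mathcal G^{*r}$, where $\mathcal G$ is the class of finite sums of shifts of $G$. The *Rouquier dimension* $\dim\mathcal D$ is the least $n$ such that $\mathcal D=\langle G\rangle_{n+1}$ for some $G$. Rouquier used it to show that Auslander's representation dimension is unbounded [Ro1, Ro2].

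Lower bounds for both dimensions come from families of objects. Let $\Lambda$ be a finite-dimensional $k$-algebra. Its *Oppermann dimension* $\operatorname{Odim}\Lambda$ is the largest $d$ for which there is a $\Lambda\otimes k[x_1,\dots,x_d]$-module $L$ with the following properties [Ri, §6]: it is finitely generated and projective over $k[x_1,\dots,x_d]$, and $L\otimes-$ is nonzero on $\operatorname{Ext}^d(S,S)$ for a dense set of simple $k[x_1,\dots,x_d]$-modules $S$. Oppermann [Op] proved, for $\Lambda$ not semisimple, that

$$\operatorname{Odim}\Lambda+2\le\operatorname{repdim}\Lambda,\qquad \operatorname{Odim}\Lambda\le\dim D^b(\operatorname{mod}\Lambda).\tag{1}$$

Ringel [Ri, 6.3] asked whether the first inequality is always an equality, which he viewed as an extension of the second Brauer–Thrall conjecture. He proved equality for tensor products of representation-infinite bipartite path algebras.

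The underlying problem is whether families are the only obstruction to generating a category in few steps. Its central geometric instance concerns the family of points of a variety $X$, which gives Rouquier's bound $\dim D^b(\operatorname{coh}X)\ge\dim X$. Orlov [Or, Conjecture 10] conjectured that equality holds for every smooth quasi-projective $X$.

**Previous results.** For smooth quasi-projective $X$ of dimension $n$, the general bounds have been Rouquier's [Ro2]:

$$n\le\dim D^b(\operatorname{coh}X)\le 2n.$$

Orlov's conjecture was known for special classes, including:

- affine varieties, projective spaces and quadrics [Ro2], and quasi-affine varieties [Ol1];
- curves [Or] and weighted projective lines [El];
- del Pezzo surfaces and some other varieties and stacks with tilting bundles [BF];
- certain blow-ups [Pi], and low-dimensional cases accessible by mirror symmetry [BC];
- toric varieties [FH, HHL].

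To my knowledge it was open even for surfaces. On the algebraic side, the bound $\operatorname{repdim}\Lambda\le3$ for tame algebras was proved recently in [CCWX].

**Theorem A.** *Let $k$ be a field of characteristic zero. Let $X$ be a smooth separated $k$-scheme of finite type and dimension $n$. Then*

$$\dim D^b(\operatorname{coh}X)=n.$$

*The same holds if $X$ is a smooth separated Deligne–Mumford stack of finite type over $k$ with quasi-projective coarse space.*

**Corollary B.** *Let $k$ be algebraically closed of characteristic zero. Let $\Lambda$ be the endomorphism algebra of a tilting bundle on a smooth projective variety or orbifold of dimension $n$. Then*

$$\operatorname{Odim}\Lambda=\dim D^b(\operatorname{mod}\Lambda)=n.$$

*Both invariants are additive under tensor products of such algebras. In particular, both equal $n$ for every tensor product of $n$ canonical algebras.*

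Here an orbifold is a connected stack as in Theorem A with trivial generic stabilizer.

Theorem A follows from a criterion for dg algebras. A dg algebra $A$ over a field $F$ is *smooth* if it is perfect over $A^e=A\otimes_FA^{\rm op}$. Put $A^!=\mathbf R\!\operatorname{Hom}_{A^e}(A,A^e)$. Let $K^{\inf}$ be the fibre of the Chern character from rational K-theory to negative cyclic homology over $\mathbb Q$.

**Theorem C.** *Let $A$ be a smooth dg algebra over $F=\mathbb Q(t_1,\dots,t_m)$, and let $n\ge0$. Suppose that the trivial square-zero extension $A\oplus A^![n]\to A$ induces an equivalence on $K^{\inf}$. Then $\dim\operatorname{Perf}(A\otimes_Fk)\le n$ for every field $k\supseteq F$.*

**Method.** A resolution of the diagonal by external products cannot prove Theorem A, since curves of positive genus have diagonal dimension two [Ol2]. Instead, we put all objects of the category into one family, parametrized by the noncommutative ring $R$ of all linear operators on a large graded vector space. The obstruction to generation by $n$ cones is then a Hochschild class over $R$. It is the image of a canonical class on $X$, essentially $1\in H^0(X,\Omega^n_X\otimes\omega_X^{-1})$.

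By Goodwillie's theorem, after a change of ground field described in §5, this class comes from the K-theory of the thickening $\operatorname{Spec}_X(\mathcal O_X\oplus\omega_X^{-1})$. The ring $R^0$ is von Neumann regular, and dévissage shows that classes coming from K-theory contribute nothing to the obstruction.

The generator obtained is not explicit. We do not treat positive characteristic, and we do not settle Ringel's question about the first inequality in (1).

## 2. Conventions and quoted results

Complexes are cohomologically graded, with the Koszul sign rule. For a dg algebra $B$, we write $D(B)$ for the derived category of left dg modules and $\operatorname{Perf}(B)$ for its compact objects. The words *graded algebra* and *graded module* mean that the differential is zero.

A *pair* $(B,N)$ over a field $F$ is a dg $F$-algebra $B$ with a dg module $N$ over $B^e=B\otimes_FB^{\rm op}$. Its Hochschild homology is

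$$HH^F_i(B,N)=H^{-i}(N\otimes^{\mathbf L}_{B^e}B).$$

It is functorial in the pair and is computed by the normalized Hochschild complex $C^F(B,N)$.

For a graded pair $(R,W)$ this complex splits according to the *internal degree* $j$, the sum of the degrees of the tensor factors. Thus

$$HH^F_i(R,W)=\bigoplus_j\operatorname{Tor}^{R^e}_{i+j}(W,R)^j.\tag{2}$$

We write $x^{(j)}$ for the component of a class $x$ in internal degree $j$.

Throughout, $K$ is the rationalized nonconnective K-theory of perfect complexes, and $HC^-$ is taken over $\mathbb Q$. We use three published results.

**(K1) Localization.** On dg categories over $\mathbb Q$, both $K$ and $HC^-$ are Morita invariant and send exact sequences to fibre sequences. There is a natural Chern character $\operatorname{ch}:K\to HC^-$. Its fibre $K^{\inf}$ therefore has the same properties. By Thomason's localization theorem, $K^{\inf}$ satisfies Zariski Mayer–Vietoris on quasi-compact separated $\mathbb Q$-schemes. See [TT, Ke, BGT, CHSW].

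**(K2) Goodwillie's theorem** ([Go]; see also [CHSW, §4] and [LT, §3]). If $I$ is a nilpotent ideal of an ordinary $\mathbb Q$-algebra $B$, then $K^{\inf}(B)\to K^{\inf}(B/I)$ is an equivalence.

**(K3) Dévissage** (Burklund–Levy [BL, Theorem 1.1]). Let $E$ be a dg algebra with $H^j(E)=0$ for $j<0$, and suppose that $H^0(E)$ is von Neumann regular. Then the natural map $K_i(H^0E)\to K_i(E)$ is an isomorphism for all $i\ge0$.

The theorem in [BL] assumes that $H^0E$ is regular coherent and that $\tau^{\ge1}E$ has Tor-amplitude in cohomological degrees $\ge1$ over $H^0E$. Both hold here, because over a von Neumann regular ring all finitely presented modules are projective and all modules are flat.

## 3. A trace with coefficients

Let $(B,N)$ be a pair over $\mathbb Q$. Let $S=B\oplus N$ be the trivial square-zero extension, with projections $p:S\to B$ and $q:S\to N$. The map $q$ is a derivation. Contraction with it is a chain map

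$$\rho:C^{\mathbb Q}(S,S)\to C^{\mathbb Q}(B,N)[1],$$

$$x_0\otimes\dots\otimes x_s\longmapsto\pm\, p(x_0)q(x_1)\otimes p(x_2)\otimes\dots\otimes p(x_s).$$

Define $\theta$ to be the composite

$$\theta:K_{i+1}(B\oplus N)\xrightarrow{\operatorname{ch}}HC^-_{i+1}(S)\longrightarrow HH^{\mathbb Q}_{i+1}(S,S)\xrightarrow{\ \rho\ }HH^{\mathbb Q}_i(B,N).$$

It is natural in the pair. Naturality for $(B,0)\to(B,N)$ shows that $\theta$ vanishes on the image of $K_{i+1}(B)$.

**Lemma 3.1.** *If $K^{\inf}(B\oplus N)\to K^{\inf}(B)$ is an equivalence, then $\theta$ is surjective for all $i$.*

*Proof.* Let $\iota:C^{\mathbb Q}(B,N)\to C^{\mathbb Q}(S,S)$ be the inclusion, and let $\beta$ be Connes' operator. For $w\in N$ and $b_l\in B$, the chain $\beta(w\otimes b_1\otimes\dots\otimes b_s)$ is the signed sum of the cyclic permutations of the tensor, each preceded by $1\otimes$. Only the term $1\otimes w\otimes b_1\otimes\dots\otimes b_s$ survives under $\rho$. Hence $\rho\beta\iota=\mathrm{id}$.

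Let $z\in C^{\mathbb Q}(B,N)$ be a cycle. Then $\beta\iota z$ is killed by the total Hochschild differential and by $\beta$. It therefore defines a class in $HC^-_{i+1}(S)$, and this class maps to zero in $HC^-_{i+1}(B)$. By hypothesis, the square formed by $K(S)\to HC^-(S)$ and $K(B)\to HC^-(B)$ is homotopy cartesian. So the class equals $\operatorname{ch}(x)$ for some $x\in K_{i+1}(S)$. Then $\theta(x)=[\rho\beta\iota z]=[z]$. ∎

## 4. The vanishing theorem

Call a graded $\mathbb Q$-algebra $R$ *periodic regular* if $R^0$ is von Neumann regular and $R$ has a unit $v$ of degree $-1$.

**Proposition 4.1.** *Let $R$ be periodic regular, let $W$ be any graded $R$-bimodule, and let $i\ge0$. Then $\theta(x)^{(1)}=0$ for every $x\in K_{i+1}(R\oplus W)$.*

The proof uses a localization sequence of the kind relating connective and periodic rings in [BM].

*Proof.* Put

$$R'=R^{\le0},\qquad W'=W^{\le1},\qquad S'=R'\oplus W'\ \subseteq\ S=R\oplus W.$$

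Then $S'$ is a graded subalgebra of $S$. Left and right multiplication by $v$ are bijective on $S$. Hence $v$ is a non-zero-divisor in $S'$, and

$$vS'=S'v=R^{\le-1}\oplus W^{\le0},\qquad S=\bigcup_{l\ge0}S'v^{-l}.$$

The quotient algebra is

$$T=S'/vS'=R^0\oplus W^1,$$

with $W^1$ in degree $1$.

*Step 1: localization.* In this proof we use right modules. The module $T$ is the cone of $v:S'[1]\to S'$, so it is perfect over $S'$. Let $\mathcal N_W$ be the thick subcategory it generates.

The right orthogonal of the shifts of $T$ consists of the dg modules on whose cohomology $v$ acts bijectively. Since $S$ is a filtered union of free left $S'$-modules, we have $H^*(Y\otimes^{\mathbf L}_{S'}S)=H^*(Y)[v^{-1}]$ for every $Y$. So restriction of scalars identifies the derived category of $S$ with this orthogonal. By the Neeman–Thomason theorem [Ne] and (K1), there is an exact sequence

$$K_{i+1}(S')\longrightarrow K_{i+1}(S)\xrightarrow{\ \partial\ }K_i(\mathcal N_W).\tag{3}$$

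It is natural in $W$.

*Step 2: dévissage.* The category $\mathcal N_W$ is the perfect derived category of $E_W=\mathbf R\!\operatorname{End}_{S'}(T)$. Since $v$ acts by zero on $T$, the description of $T$ as a cone gives

$$H^*(E_W)\cong T\oplus T[-2].$$

Thus $E_W$ has no negative cohomology, and $H^0(E_W)=R^0$, acting on $T$ by left multiplication.

Base change along $S'\to R'$ sends $T$ to $R'/vR'=R^0$. It induces a map $E_W\to E_0$ which is the identity on $H^0$. By (K3), the map

$$K_i(\mathcal N_W)\longrightarrow K_i(\mathcal N_0)\tag{4}$$

is an isomorphism.

*Step 3: conclusion.* Let $x\in K_{i+1}(S)$. The projection $S\to R$ is split, and $\theta$ kills the image of $K_{i+1}(R)$. We may therefore assume that $x$ maps to zero in $K_{i+1}(R)$. By naturality of (3) and injectivity of (4), we get $\partial x=0$. So $x$ lifts to some $y\in K_{i+1}(S')$, and $\theta(x)^{(1)}$ is the image of $\theta(y)^{(1)}\in HH_i^{\mathbb Q}(R',W')$.

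A homogeneous tensor in $C^{\mathbb Q}(R',W')$ has internal degree $1$ exactly when its first factor lies in $W^1$ and all its other factors lie in $R^0$. Hence the quotient map $(R',W')\to(R^0,W^1)$ is an isomorphism on Hochschild homology in internal degree $1$.

This quotient map sends $\theta(y)$ to $\theta(\bar y)$, where $\bar y$ is the image of $y$ in $K_{i+1}(T)$. By (K3) applied to $T$, the class $\bar y$ comes from $K_{i+1}(R^0)$. So $\theta(\bar y)=0$, and therefore $\theta(y)^{(1)}=0$. ∎

## 5. Changing the ground field

Goodwillie's theorem concerns Hochschild homology over $\mathbb Q$, while our obstruction lies in Hochschild homology over $F=\mathbb Q(t_1,\dots,t_m)$. The natural map $HH^{\mathbb Q}\to HH^F$ need not be surjective. We use a map in the other direction, which amounts to multiplication by $dt_1\wedge\dots\wedge dt_m$.

**Lemma 5.1.** *There is a homomorphism*

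$$\nu:HH^F_i(B,N)\longrightarrow HH^{\mathbb Q}_{i+m}(B,N),$$

*natural in pairs over $F$, with the following properties for graded pairs $(R,W)$.*

1. *It preserves internal degree.*
2. *It is injective if $R$ has $\mathbb Q$-linear derivations $\partial_1,\dots,\partial_m$ of degree zero with $\partial_a(t_b)=\delta_{ab}$.*

*Proof.* The elements $y_a=t_a\otimes1-1\otimes t_a$ form a regular sequence in $F\otimes_{\mathbb Q}F$, with quotient $F$. Let $\Xi$ be the exterior $\mathbb Q$-algebra on generators $\xi_1,\dots,\xi_m$ of degree $-1$. Form the Koszul dg algebra

$$\mathcal E=(B\otimes_{\mathbb Q}B^{\rm op})\otimes\Xi,\qquad d\xi_a=y_a.$$

As a complex of $F\otimes_{\mathbb Q}F$-modules, $B\otimes_{\mathbb Q}B^{\rm op}$ is a sum of shifted free modules and a contractible complex. So the map $\mathcal E\to B^e$ killing the $\xi_a$ is a quasi-isomorphism.

The $y_a$ act by zero on $B$. Hence

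$$\mathcal E\otimes^{\mathbf L}_{B\otimes_{\mathbb Q}B^{\rm op}}B=B\otimes\Xi,$$

with zero Koszul differential. We obtain natural identifications

$$HH^F_i(B,N)=H^{-i}(N\otimes^{\mathbf L}_{\mathcal E}B),\qquad HH^{\mathbb Q}_i(B,N)=H^{-i}\big(N\otimes^{\mathbf L}_{\mathcal E}(B\otimes\Xi)\big).$$

The $\mathcal E$-submodule $B\,\xi_1\cdots\xi_m$ of $B\otimes\Xi$ is killed by every $\xi_a$ and is isomorphic to $B[m]$. Define $\nu$ by its inclusion. This construction is natural.

(1) Multiplication by $2^j$ in degree $j$ is an automorphism of the pair $(R,W)$. On Hochschild homology, its $2^j$-eigenspace is the part of internal degree $j$. By naturality, $\nu$ preserves these eigenspaces.

(2) The formula

$$r\longmapsto\exp(\varepsilon_1\partial_1)\cdots\exp(\varepsilon_m\partial_m)(r)$$

defines a graded algebra homomorphism $R\to R[[\varepsilon_1,\dots,\varepsilon_m]]$, with power series taken degreewise. It sends $t_a$ to $t_a+\varepsilon_a$.

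Let $\widetilde R=R[z_1,\dots,z_m]$, with the $z_a$ of degree zero. Give it the usual right $R$-action. Give it the left action defined by the homomorphism above, with $\varepsilon_a$ acting as the locally nilpotent operator $\partial/\partial z_a$. The inclusion of constants $R\to\widetilde R$ is then a map of bimodules over $\mathbb Q$, and $y_a$ acts on $\widetilde R$ as $\partial/\partial z_a$.

The induced $\mathcal E$-module $\widetilde R\otimes\Xi$ is the Koszul complex of the operators $\partial/\partial z_a$. By the polynomial Poincaré lemma, its cohomology is $R\,\xi_1\cdots\xi_m$. So the composite

$$R[m]\longrightarrow R\otimes\Xi\longrightarrow\widetilde R\otimes\Xi$$

is a quasi-isomorphism of $\mathcal E$-modules. Applying $W\otimes^{\mathbf L}_{\mathcal E}-$ shows that $\nu$ is split injective. ∎

## 6. Proof of Theorem C

The hypothesis and conclusion are invariant under quasi-isomorphism. We may therefore assume that $A$ is a cofibrant dg $F$-algebra. Choose a semifree $A^e$-module $M$ representing $A^![n]$. In this section, unadorned tensor products are over $F$.

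### 6.1. Splitting the bar resolution

**Proposition 6.1.** *Let $R$ be a periodic regular graded $F$-algebra with derivations as in Lemma 5.1(2). Let $f:A\to R$ be a homomorphism of dg $F$-algebras. Then, in $D(A\otimes R^{\rm op})$, the bimodule $R$ is a direct summand of an object of $\mathcal S^{*(n+1)}$, where*

$$\mathcal S=\{Z\otimes R: Z\in D(A)\}.$$

*Proof.* Truncating the bar resolution gives an exact sequence of graded $R$-bimodules

$$0\to\Omega\to R^{\otimes(n+2)}\to\dots\to R^{\otimes2}\to R\to0.\tag{5}$$

Let $Y$ be the total complex of $R^{\otimes(n+2)}\to\dots\to R^{\otimes2}$. In $D(R^e)$ we have a triangle

$$Y\longrightarrow R\xrightarrow{\ \psi\ }\Omega[n+1]\longrightarrow Y[1].$$

As an $A$–$R$-bimodule, $Y$ has a filtration with the $n+1$ quotients $R^{\otimes(s+1)}[s]\otimes R$, for $0\le s\le n$. So $Y\in\mathcal S^{*(n+1)}$. It suffices to show that $\psi$ becomes zero in $D(A\otimes R^{\rm op})$.

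*Step 1: the obstruction as a Hochschild class.* Put $Q=R\otimes_AM\otimes_AR$. This is a semifree dg $R^e$-module. For $U\in D(R^e)$ there are natural isomorphisms

$$
\begin{aligned}
\operatorname{Hom}_{D(A\otimes R^{\rm op})}(R,U)&\cong\operatorname{Hom}_{D(A^e)}(A,U)\\
&\cong H^{-n}(M\otimes_{A^e}U)\\
&\cong H^{-n}(Q\otimes_{R^e}U).
\end{aligned}\tag{6}
$$

The first is adjunction, because $R=A\otimes^{\mathbf L}_AR$ is induced from the diagonal bimodule $A$. The second holds naturally for all $U\in D(A^e)$, because $A$ is perfect over $A^e$ with dual $M[-n]$. The third is associativity of the tensor product.

Let $e\in HH_n^F(A,M)$ correspond to $\mathrm{id}_A$ under the second isomorphism, taken with $U=A$. The first isomorphism sends $\mathrm{id}_R$ to $f$. So (6) sends $\mathrm{id}_R$ to the image $e_Q\in HH^F_n(R,Q)$ of $e$ under the map of pairs $(A,M)\to(R,Q)$. By naturality, (6) sends $\psi$ to

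$$\psi_*(e_Q)\in H^1(Q\otimes_{R^e}\Omega).$$

We must show that this class is zero.

*Step 2: passage to a graded bimodule.* Since $R$ has zero differential, $dQ$ is a sub-bimodule of $Q$. Put $W=Q/dQ$. This is a graded bimodule, and $Q\to W$ is a map of dg bimodules. Let $e_W\in HH^F_n(R,W)$ be the image of $e_Q$.

Consider the composite

$$H^1(Q\otimes_{R^e}\Omega)\to H^1(W\otimes^{\mathbf L}_{R^e}\Omega)=\bigoplus_{j\ge1}\operatorname{Tor}^{R^e}_{j-1}(W,\Omega)^j\to(W\otimes_{R^e}\Omega)^1,\tag{7}$$

where the last map is the projection onto the summand $j=1$.

The differential of $Q\otimes_{R^e}\Omega$ is $d\otimes1$. By right exactness, its cokernel is $W\otimes_{R^e}\Omega$. Thus (7) is the inclusion of cycles modulo boundaries into chains modulo boundaries. In particular, (7) is injective.

The map (7) sends $\psi_*(e_Q)$ to $\psi_*(e_W)^{(1)}$. With coefficients in $W$, the map $\psi_*$ is, up to sign, the iterated connecting homomorphism on Tor for the graded sequence (5). It therefore preserves internal degree. So it suffices to prove that $e_W^{(1)}=0$.

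*Step 3: K-theory.* By the hypothesis of Theorem C and Lemma 3.1, there is an element $x\in K_{n+m+1}(A\oplus M)$ with $\theta(x)=\nu(e)$. Let $x_W$ be its image in $K_{n+m+1}(R\oplus W)$. Naturality of $\theta$ and $\nu$ gives $\nu(e_W)=\theta(x_W)$. By Lemma 5.1(1) and Proposition 4.1,

$$\nu\big(e_W^{(1)}\big)=\theta(x_W)^{(1)}=0.$$

By Lemma 5.1(2), we conclude that $e_W^{(1)}=0$. ∎

### 6.2. Extracting a generator

We use a standard factorization lemma; compare [BV, §2.2] and [Ro2, §3].

**Lemma 6.2.** *In a triangulated category with direct sums, let $\mathcal S$ be a class of objects and $\mathcal G$ a class of compact objects. Suppose that every map from a compact object to an object of $\mathcal S$ factors through an object of $\mathcal G$. Then the same holds for $\mathcal S^{*r}$ and $\mathcal G^{*r}$, for every $r\ge1$.*

*Proof.* We use induction on $r$. Take a triangle $Y'\to Y\to Y''\to Y'[1]$ with $Y'\in\mathcal S^{*(r-1)}$ and $Y''\in\mathcal S$. Let $c:C\to Y$ be a map with $C$ compact.

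Factor $C\to Y''$ through some $G''\in\mathcal G$, and let $C'$ be the fibre of $C\to G''$. Then $C'$ is compact, and $C'\to Y$ lifts to $Y'$. By induction, this lift factors through some $G'\in\mathcal G^{*(r-1)}$.

Let $G$ be the homotopy pushout of $C\leftarrow C'\to G'$. The maps $C\to Y$ and $G'\to Y$ agree on $C'$, so $c$ factors through $G$. The cone of $G'\to G$ is $G''$, so $G\in\mathcal G^{*r}$. ∎

*Proof of Theorem C.* Write $A_k=A\otimes k$. Put

$$Z=\bigoplus_{E}\ \bigoplus_{j\in\mathbb Z}E[j],$$

where $E$ runs over a set of representatives of the isomorphism classes in $\operatorname{Perf}(A_k)$. Let $H=H^*(Z)$, and let $R=\operatorname{End}_k^*(H)$ be the graded algebra of all homogeneous $k$-linear operators on $H$.

*The algebra $R$ satisfies the hypotheses of Proposition 6.1.* The ring $R^0=\prod_j\operatorname{End}_k(H^j)$ is von Neumann regular. An isomorphism $H\cong H[1]$ gives a unit of degree $-1$. For the derivations, extend $\partial/\partial t_a$ to a derivation of $k$, which is possible in characteristic zero. Applying it to coordinates in a homogeneous basis of $H$ gives a $\mathbb Q$-linear operator $\nabla_a$ on $H$. Then $\partial_a=[\nabla_a,-]$ preserves $k$-linear operators. It is a derivation of $R$ with $\partial_a(t_b)=\delta_{ab}$.

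*The module $Z$ is given by a homomorphism $f:A\to R$.* Write $Z=H\oplus C$ as a complex of $k$-vector spaces, with $C$ contractible. The inclusion

$$R\times\operatorname{End}^*_k(C)\longrightarrow\operatorname{End}^*_k(Z)$$

is a quasi-isomorphism of dg algebras. Since $A$ is cofibrant, its action on $Z$ is homotopic to an action through this subalgebra.

Homotopic actions define isomorphic objects of $D(A_k)$. Indeed, a homotopy makes $Z\otimes_{\mathbb Q}\mathbb Q[s,ds]$ into an $A_k$-module, and evaluation at $s=0$ and $s=1$ gives quasi-isomorphisms to the two modules. Projecting to $R$, we obtain $f:A\to R$ such that the resulting $A_k$-module $H$ is isomorphic to $Z$ in $D(A_k)$.

*First use of compactness.* The bimodule $R$ is compact in $D(A\otimes R^{\rm op})$, because it is induced from the perfect $A^e$-module $A$. Every dg $A$-module is quasi-isomorphic to a filtered union of finite semifree modules. So Lemma 6.2 applies to the class $\mathcal S$ of Proposition 6.1 and to

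$$\mathcal G=\{P\otimes R:P\in\operatorname{Perf}(A)\}.$$

Apply it to the split monomorphism given by Proposition 6.1. We obtain $P_0,\dots,P_n\in\operatorname{Perf}(A)$ such that $R$ is a direct summand of an object of

$$(P_0\otimes R)*\dots*(P_n\otimes R).$$

Now apply the exact functor $-\otimes^{\mathbf L}_RH:D(A\otimes R^{\rm op})\to D(A_k)$. It shows that $Z$ is a direct summand of an object of

$$(P_0\otimes H)*\dots*(P_n\otimes H).$$

Each $P_l\otimes H$ is a direct sum of shifts of $P_l\otimes k$.

*Second use of compactness.* Every $E\in\operatorname{Perf}(A_k)$ is a compact direct summand of $Z$. Apply Lemma 6.2 in $D(A_k)$, taking for $\mathcal S$ the arbitrary sums, and for $\mathcal G$ the finite sums, of shifts of the modules $P_l\otimes k$. It gives

$$E\in\langle G\rangle_{n+1},\qquad G=\bigoplus_{l=0}^nP_l\otimes k.$$

The perfect module $G$ does not depend on $E$. Hence $\dim\operatorname{Perf}(A_k)\le n$. ∎

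## 7. Proof of Theorem A

The lower bound $\dim D^b(\operatorname{coh}X)\ge n$ is proved in [Ro2, §7] for schemes and in [BF, §2] for stacks. We prove the upper bound. By treating connected components separately, we may assume that $X$ has pure dimension $n$.

**Reduction of the ground field.** There is a model $X_1$ of $X$, satisfying the same hypotheses, over a finitely generated subfield $k_1\subseteq k$. The field $k_1$ is finite and separable over some $F=\mathbb Q(t_1,\dots,t_m)$. So $X_1$ is smooth of dimension $n$ over $F$, and $X$ is open and closed in $X_1\times_Fk$. It suffices to bound the dimension of $D^b(\operatorname{coh}(X_1\times_Fk))$.

From now on we write $X$ for $X_1$, regarded over $F$, and $\omega$ for $\omega_{X/F}$.

**Standard facts.** We use the following properties of $X$.

- **(a)** The compact objects of $D_{qc}(X)$ are the perfect complexes, and $\operatorname{Perf}(X)=D^b(\operatorname{coh}X)$. There is a compact generator $G$ which is a bounded complex of vector bundles. Duals, external products, and pullbacks along affine morphisms of compact generators are compact generators.
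- **(b)** There is a finite Zariski cover $\mathfrak U$ such that, for every intersection $U$ of its members, $\operatorname{QCoh}(U)$ has a projective generator $V_U$ which is a vector bundle, and quasi-coherent sheaves on $U$ have no higher cohomology.

For schemes, (a) follows from [BV, §3] and the resolution property. For (b), take an affine cover and $V_U=\mathcal O_U$.

A stack as in Theorem A has the resolution property and a generating vector bundle [Kr, §§4–5]. Then (b) holds for the preimage of an affine cover of the coarse space. Fact (a) follows from [HR] and [BFN]. Thomason's localization theorem, and hence the Mayer–Vietoris property in (K1), holds for these stacks and for their finite thickenings by [HR, Theorem A].

**The dg algebra and its dual.** Let

$$A=\check C(\mathfrak U,\mathcal End\,G),\qquad M=\check C(\mathfrak U,\mathcal End\,G\otimes\omega^{-1})$$

be the Čech complexes, with cup products. Then $A$ is a dg $F$-algebra and $M$ is a dg bimodule. By (a), the functor $\mathbf R\Gamma(G\otimes-)$ identifies $D_{qc}(X)$ with $D(A)$. After extension of scalars, it identifies $D^b(\operatorname{coh}(X\times_Fk))$ with $\operatorname{Perf}(A\otimes_Fk)$.

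Likewise, the functor

$$\mathcal Q\longmapsto\mathbf R\Gamma\big(X\times X,(G\boxtimes G^\vee)\otimes\mathcal Q\big)$$

is an equivalence $D_{qc}(X\times X)\simeq D(A^e)$. It sends $\Delta_*\mathcal O_X$ to $A$ and $\Delta_*\omega^{-1}$ to $M$. The diagonal $\Delta$ is finite and $X\times X$ is smooth, so $\Delta_*\mathcal O_X$ is perfect. Thus $A$ is smooth.

Under this equivalence, duality of perfect bimodules corresponds to $\mathcal Q\mapsto\mathcal Q^\vee$ followed by interchanging the two factors. Grothendieck duality for $\Delta$ gives

$$(\Delta_*\mathcal O_X)^\vee\simeq\Delta_*\omega^{-1}[-n].$$

Therefore $A^![n]\simeq M$.

**The hypothesis of Theorem C.** Consider the square-zero thickening

$$\pi:X'=\operatorname{Spec}_X(\mathcal O_X\oplus\omega^{-1})\longrightarrow X.$$

Since $\pi$ is affine, $\pi^*G$ is a compact generator on $X'$. Its Čech endomorphism algebra is $A\oplus M$, and the functor $\pi^*$ corresponds to the inclusion $A\to A\oplus M$. This inclusion is a section of the projection. So it suffices to show that

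$$\pi^*:K^{\inf}(X)\longrightarrow K^{\inf}(X')$$

is an equivalence.

By Mayer–Vietoris, we may replace $X$ by an intersection $U$ as in (b). The perfect complexes on $U$ and on $\pi^{-1}U$ are those over the ordinary $\mathbb Q$-algebras

$$\operatorname{End}(V_U)\qquad\text{and}\qquad\operatorname{End}(V_U)\oplus\operatorname{Hom}(V_U,V_U\otimes\omega^{-1}),$$

respectively. The second is a split square-zero extension of the first, so (K2) gives the required equivalence.

Theorem C now gives $\dim D^b(\operatorname{coh}(X\times_Fk))\le n$. ∎

## 8. Finite-dimensional algebras

*Proof of Corollary B.* Let $\Lambda=\operatorname{End}(V)$ for a tilting bundle $V$ on $X$. The case $n=0$ is trivial, so assume $n\ge1$. The functor $\mathbf R\Gamma(V\otimes-)$ is an equivalence $D^b(\operatorname{coh}X)\simeq D^b(\operatorname{mod}\Lambda)$. Theorem A and (1) give

$$\operatorname{Odim}\Lambda\le\dim D^b(\operatorname{mod}\Lambda)=n.$$

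For the reverse inequality, choose a nonempty affine open subscheme $U\subseteq X$ and a Noether normalization $h:U\to\mathbb A^n$. Since $U$ is smooth, $h$ is finite and faithfully flat. So the $\Lambda$-module $L=\Gamma(U,V)$ is finitely generated and projective over $k[x_1,\dots,x_n]$.

Let $S$ be a simple $k[x_1,\dots,x_n]$-module. Under the derived equivalence, the map induced by $L\otimes-$ on $\operatorname{Ext}^n(S,S)$ becomes

$$h^*:\operatorname{Ext}^n_{\mathbb A^n}(S,S)\longrightarrow\operatorname{Ext}^n_U(h^*S,h^*S)=\operatorname{Ext}^n_X(h^*S,h^*S).$$

The source is nonzero, and the map is injective by faithful flatness. Hence $\operatorname{Odim}\Lambda\ge n$.

External products of tilting bundles are tilting bundles, which gives additivity. Canonical algebras are endomorphism algebras of tilting bundles on weighted projective lines [GL], which gives the last assertion. ∎

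Thus Ringel's inequality

$$\operatorname{Odim}(\Lambda\otimes\Lambda')\ge\operatorname{Odim}\Lambda+\operatorname{Odim}\Lambda'$$

from [Ri, 7.2] is an equality on this class of algebras. The usual upper bound by global dimension does not suffice here: a tensor product of $n$ non-hereditary canonical algebras has global dimension $2n$.

Theorem A also applies to tensor powers of Dynkin path algebras. The algebras $(kA_2)^{\otimes3}$ and $(kA_3)^{\otimes2}$ are derived equivalent to the weighted projective lines of types $(3,3,3)$ and $(2,4,4)$ [KLM]. Taking products gives the following result, which Elagin [El] obtained for $n\le2$.

**Corollary 8.1.** *Over an algebraically closed field $k$ of characteristic zero, for every $n\ge1$,*

$$\dim D^b\big(\operatorname{mod}(kA_2)^{\otimes3n}\big)=\dim D^b\big(\operatorname{mod}(kA_3)^{\otimes2n}\big)=n.$$
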